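# Planar traveling waves of prescribed subsonic speed for nonlinear Schrödinger equations with general nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mariş proved that nonlinear Schrödinger equations with nonzero background have finite-energy traveling waves at every subsonic speed in dimensions at least three. In the plane this was known only for the Gross–Pitaevskii nonlinearity. We prove it for the cubic–quintic equation, for every nonlinearity that is concave above the background density, and for every polynomial nonlinearity of degree at most four. For general nonlinearities, under mild regularity and growth conditions, we obtain every subsonic speed except those carrying both a dark and a bright kink. For a class containing the Gross–Pitaevskii and cubic–quintic equations, we also show that the action alone bounds the energy and that least-action waves exist.

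## 1. Introduction

Traveling waves $\Psi=\psi(x+ct,y)$ of $i\Psi_t+\Delta\Psi+F(|\Psi|^2)\Psi=0$ solve
$$ic\psi_x+\Delta\psi+F(|\psi|^2)\psi=0\quad\text{in }\mathbb R^2.\tag{1.1}$$
Throughout we assume:

**(F1)** $F:[0,\infty)\to\mathbb R$ is continuous, $f(\zeta)=F(|\zeta|^2)\zeta$ is $C^1$ on $\mathbb C\simeq\mathbb R^2$, $F$ is $C^2$ near $1$, and $F(1)=0>F'(1)$.

The sound speed is $c_s=\sqrt{-2F'(1)}$ and the potential is $V(s)=\int_s^1F$. Write $\langle a,b\rangle=\operatorname{Re}(a\bar b)$ and
$$e=|\nabla\psi|^2+(1-|\psi|^2)^2,\qquad E(\psi)=\int e,\qquad A(\psi)=\int|\psi_y|^2 .$$
A *wave* for $(c,F)$ is a bounded solution of (1.1) with $E(\psi)<\infty$. By a Pohozaev identity [13, Prop. 4.1], its action is $2A(\psi)$; we use this only to interpret our results. The Morse index $\operatorname{ind}\psi$ is the supremum of the dimensions of real subspaces of $C_c^\infty(\mathbb R^2,\mathbb C)$ on which the form
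$$Q_\psi(\varphi)=\int|\nabla\varphi|^2+c\langle i\varphi,\varphi_x\rangle-\langle Df(\psi)\varphi,\varphi\rangle$$
is negative definite.

### Previous results

The first conjecture of the Roberts programme (see [14]) predicts nonconstant waves at every speed $c\in(0,c_s)$. The two main models are the Gross–Pitaevskii (GP) nonlinearity $F=1-s$ and the cubic–quintic nonlinearity $F=(1-s)(s-\alpha)$, $0<\alpha<1$.

- In dimensions at least three, Mariş [14] proved this for general $F$. His method does not apply in the plane.
- In the plane, Chiron and Mariş [6] constructed waves for general $F$ by constrained minimization. Their speeds are Lagrange multipliers and are not known to fill an interval. Perturbative constructions give speeds near $c_s$ [5] and, for certain nonlinearities of cubic–quintic type, near $0$ [11].
- For planar GP, Bellazzini and Ruiz [1] obtained almost every speed. Gui, Lai, Qin and Wei [9] obtained every speed by proving $E\le C(A+\operatorname{ind})$. They also minimized the action among nonconstant waves of index at most one.
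- Juneman, Li and Wei [10] then solved the analogous existence problem for the easy-plane Landau–Lifshitz equation.

To my knowledge, the full planar range for (1.1) was known only for GP.

### New results

Fix $c\in(0,c_s)$ and put
$$W(s)=V(s)-\frac{c^2(1-s)^2}{4s}.$$
Then $W(1)=W'(1)=0<W''(1)$. Call $c$ a *dark kink speed* if some $s_*\in(0,1)$ satisfies $W(s_*)=W'(s_*)=0$, with $W>0$ strictly between $s_*$ and $1$. Call $c$ a *bright kink speed* if the same holds for some $s_*>1$. Let $\Sigma$ be the set of speeds that are **both** dark and bright kink speeds.

Our condition at large densities is:

**(F2)** Either (i) $F(s_1)<-c^2/4$ for some $s_1>1$, or (ii) there are $p\ge0$ and $C$ such that, for large $s$,
$$C^{-1}s^p\le F(s)+c^2/4\le Cs^p,\qquad |sF'(s)|\le Cs^p.$$

**Theorem 1.** *Let $c\in(0,c_s)\setminus\Sigma$ and assume (F2). Then there is a nonconstant wave of speed $c$ and Morse index at most one.*

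**Corollary 2.** *There is a nonconstant wave at **every** speed $c\in(0,c_s)$ if $F$ is a polynomial of degree at most four, or if*
$$F(s)\le\tfrac12F'(1)(1-s^{-2})\quad\text{for all }s\ge1.\tag{$\star$}$$
*For a polynomial of any degree, there is one at all but finitely many subsonic speeds.*

Condition $(\star)$ places no restriction on $F$ in $[0,1)$. It holds whenever $F$ is concave on $[1,\infty)$, so the planar cubic–quintic case is settled. It also holds whenever $s^3F'(s)\le F'(1)$ for $s\ge1$. This covers the saturable models $(1+\alpha s)^{-k}-(1+\alpha)^{-k}$ with $\alpha>0$ and $0<k\le2$.

The main step is an a priori bound.

**Theorem 3.** *Let $c_n\to c\in(0,c_s)$, $\tau_n\to0$ and $F_n(s)=F(s)+2\tau_n(1-s)$. Let $\psi_n$ be waves for $(c_n,F_n)$ with $|\psi_n|\le M$ and $A(\psi_n)\le A_0$. Assume that*

*(a) $W>0$ on $(1,\infty)$, or*

*(b) $c\notin\Sigma$ and $\sup_n\operatorname{ind}\psi_n<\infty$.*

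*Then $\sup_nE(\psi_n)<\infty$.*

Case (a) needs no index bound. The following consequence is new even for GP, although our bound is not linear in $A$ as the one in [9] is.

**Corollary 4.** *Assume $(\star)$. Waves with bounded action and with speeds in a compact subset of $(0,c_s)$ have bounded energy. For every $c\in(0,c_s)$, the infimum of the action over all nonconstant waves of speed $c$ is attained.*

**What is not covered.** I do not know whether waves exist at speeds in $\Sigma$. Such a speed requires a coincidence: the function
$$h(s)=4sV(s)/(1-s)^2$$
must have two critical points, on opposite sides of $1$, with the same value $c^2$. Our regularity and growth assumptions are also somewhat stronger than those of [14].

### Method

The starting idea is that of [9]. The action controls $\psi_y$, so a wave of bounded action is close to a one-dimensional solution at most points, and the index limits how often that solution is unstable.

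The proof in [9] then needs $|q'|^2-V\ge\delta(|q'|^2+V)$ for all stable one-dimensional solutions $q$. This fails for general $F$. For the cubic–quintic equation with $\alpha<1/3$ and $c^2<4\alpha$, the solution $q=0$ is stable and $V(0)>0$.

We replace that inequality by two arguments. First, an anisotropic Sobolev inequality shows that both first integrals of the one-dimensional equation are small outside boundedly many discs. Second, if the energy diverges, the wave concentrates along vertical segments, and conservation of transverse momentum shows that these segments cannot end.

## 2. Conservation laws

In this section $\psi$ is a wave for $(c,F)$ with $|\psi|\le M$ and $A(\psi)\le A_0$. Constants depend on $M,A_0,c,F$. They are uniform when $c$ varies slightly and $F$ is replaced by $F+2\tau(1-s)$ with $\tau$ small.

Elliptic regularity bounds $\psi$ in $C^{2,1/2}(\mathbb R^2)$. Since $(\Delta+ic\partial_x)\psi_y=-Df(\psi)\psi_y$, the Fourier transform gives
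$$\|\psi_y\|_{H^2}\le C\|\psi_y\|_2.\tag{2.1}$$
Put $s=|\psi|^2$ and $\eta=1-s$. The function $\eta$ is Lipschitz and in $L^2$, so it tends to $0$ at infinity. Define
$$(j_1,j_2)=\langle i\psi,\nabla\psi\rangle,\qquad J=j_1-\tfrac c2\eta,\qquad T=2\langle\psi_x,\psi_y\rangle,$$
$$D=|\psi_x|^2-|\psi_y|^2-V(s),\qquad Z=|J|+|D|+|\psi_y|.$$
Take the scalar product of (1.1) with $i\psi$, $\psi_x$, $\psi_y$ and $\psi$, and use $2\langle i\psi_x,\psi_y\rangle=\partial_xj_2-\partial_yj_1$. This gives
$$J_x+\partial_yj_2=0,\qquad D_x+T_y=0,\tag{2.2}$$
$$\partial_y(D+2V+cj_1)=\partial_x(T+cj_2),\tag{2.3}$$
$$(-\Delta+\nu^2)\eta=2cJ+R,\tag{2.4}$$
where $\nu^2=c_s^2-c^2>0$ and $R=2|\nabla\psi|^2+c_s^2\eta-2sF(s)$. By (F1),
$$|R|+|V|+|D|+|T|\le Ce.$$
The identity $s|\psi_x|^2=\frac14\eta_x^2+j_1^2$ becomes
$$\tfrac14\eta_x^2=sW(s)+s(D+|\psi_y|^2)-J^2-c\eta J=sW(s)+O(Z).\tag{2.5}$$
Here $sW(s)$ is extended continuously to $s=0$.

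Equation (2.4) also reads $\frac12\Delta s=|\nabla\psi|^2+cj_1-sF\ge-s(F+c^2/4)$. Evaluating at a maximum of $s$ gives, for waves and for doubly periodic solutions,
$$s_1>1\ \text{ and }\ F<-c^2/4\text{ on }[s_1,\infty)\quad\Longrightarrow\quad|\psi|^2<s_1.\tag{2.6}$$

Let $G=(-\Delta+\nu^2)^{-1}$. It is convolution with a positive integrable kernel. Set
$$P(s)=2V(s)+\tfrac{c^2}2(1-s)=2W(s)+\frac{c^2(1-s)}{2s},\qquad N=D+2V+\tfrac{c^2}2GR.$$
By (2.4),
$$|N|\le C(e+Ge),\qquad N=P(s)+D-c^3GJ,\tag{2.7}$$
and (2.3) becomes
$$\partial_y(N+\mathcal LJ)=\partial_x(T+cj_2),\qquad\mathcal L=c+c^3G.\tag{2.8}$$
The symbol $m(\xi)$ of $\mathcal L$ satisfies $c\le m\le C$. Convolution equations of this kind were used by Gravejat [8].

The first estimate below is the weak form of an anisotropic Sobolev inequality [2], familiar from the Kadomtsev–Petviashvili equation [3].

**Lemma 5.** *Let $u,u_y,g\in L^2(\mathbb R^2)$ satisfy $u_x+g_y=0$, and put $a=\|u_y\|_2+\|g\|_2$. With an absolute constant $C$,*
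$$|\{|u|>\lambda\}|\le C(a/\lambda)^6,\qquad\|u\|_2^2\le Ca^{6/5}\|\hat u\|_\infty^{4/5}.$$

*Proof.* Let $k(\xi)=\xi_2^2+\xi_1^2/\xi_2^2$. Then $\int k|\hat u|^2\le a^2$ and $\int_{|\xi_2|\le r}k^{-1}=2\pi r$. So the part of $u$ with frequencies $|\xi_2|\le r$ is bounded by $Ca\sqrt r$, and the rest has $L^2$ norm at most $a/r$. Choose $r$ with $Ca\sqrt r=\lambda/2$ and apply Chebyshev's inequality.

For the second estimate, note that $\{k\le r^2\}\subset\{|\xi_1|\le r^2,\ |\xi_2|\le r\}$. Hence $\|u\|_2^2\le4r^3\|\hat u\|_\infty^2+a^2r^{-2}$. Optimize in $r$. ∎

**Lemma 6.**

1. *For each $\lambda>0$, the set $\{Z\ge\lambda\}$ is covered by $C(\lambda)$ unit discs.*
2. $\|Z\|_2^2\le C(1+E^{4/5})$.
3. *For $\Phi\in C_c^\infty(\mathbb R^2)$, we have $|\int N\Phi_{xy}|\le C\|\nabla^2\Phi\|_2$.*
4. *If $\psi$ is nonconstant, then $\|e\|_\infty\ge1/C$.*

*Proof.* By (2.1), the functions $J_y,D_y,j_2,T$ are bounded in $L^2$. By (2.2), Lemma 5 applies to $J$ and $D$ with $a\le C$. Thus $|\{Z\ge\lambda/2\}|\le C(\lambda)$. Since $Z$ is uniformly Lipschitz, (1) follows.

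Solving (2.2) and (2.8) in Fourier variables gives
$$(m\xi_2^2+c\xi_1^2)\hat J=\xi_1\xi_2\hat T-\xi_2^2\hat N,\qquad(m\xi_2^2+c\xi_1^2)\hat j_2=\xi_1\xi_2\hat N-\xi_1^2\hat T.$$
Therefore
$$|\hat J|+|\hat j_2|\le C(|\hat T|+|\hat N|).\tag{2.9}$$
In particular $\|\hat J\|_\infty\le CE$. Also $\|\hat D\|_\infty\le CE$, so Lemma 5 gives (2).

By (2.8) and (2.2),
$$\int N\Phi_{xy}=\int(T+cj_2)\Phi_{xx}+\int j_2\,\mathcal L\Phi_{yy},$$
which proves (3).

Finally, $s|\nabla\psi|^2=\frac14|\nabla\eta|^2+j_1^2+j_2^2$ gives
$$e\le C(|\nabla\eta|^2+\eta^2+J^2+j_2^2)\quad\text{where }|\eta|\le\tfrac12.\tag{2.10}$$
If $\|e\|_\infty\le1/4$, then (2.10), (2.4) and (2.9) yield $E\le C\|e\|_2^2\le C\|e\|_\infty E$. This proves (4). ∎

Fix $\delta\in(0,1/4)$ such that $W(s)>0$ for $0<|1-s|\le2\delta$, and small enough for the next proof. Define the bounded open sets
$$S^\pm=\{\pm\eta>\delta\},\qquad S=S^+\cup S^-,\qquad U_r=\{z\in\mathbb R^2:\operatorname{dist}(z,S)<r\}.$$

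**Lemma 7.** *For $r\ge1$,*
$$\int_{\mathbb R^2\setminus U_r}e\le C\big(r^{-2}E+\|Z\|_2^2\big),\qquad|U_r|\le C_rE.$$
*The projections of $S$ on the $x$-axis and the $y$-axis have measure at most $CE^{1/2}$ and $CE$, respectively.*

*Proof.* Let $\zeta=\min(1,\operatorname{dist}(\cdot,S)/r)$ and test (2.4) with $\zeta^2\eta$. Since $|\eta|\le\delta$ where $\zeta\ne0$, Young's inequality gives
$$\int\zeta^2(|\nabla\eta|^2+\eta^2)\le Cr^{-2}E+C\|J\|_2^2+C\delta\int\zeta^2e,$$
with $C$ independent of $\delta$. Use (2.10) and absorb the last term.

Since $\eta$ is Lipschitz, $\int_{B(z,r+1)}\eta^2\ge1/C$ for each $z\in U_r$. Integrating in $z$ bounds $|U_r|$.

On each horizontal line meeting $S$ we likewise have $\int\eta^2dx\ge1/C$. On each vertical line meeting $S$ we have $\int2|\eta\eta_y|\,dy\ge\delta^2$. Integrate these two inequalities and use $\|\eta_y\|_2\le C$. ∎

## 3. One-dimensional profiles

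A *profile* is a solution $q:\mathbb R\to\mathbb C$ of $q''+icq'+f(q)=0$ with $|q|\le M$ and $J=D=0$. That is,
$$\langle iq,q'\rangle=\tfrac c2\eta_q,\qquad|q'|^2=V(|q|^2),\qquad\text{where }\eta_q=1-|q|^2.$$
The first identity shows that $q$ has no zeros. Writing $q=\rho e^{i\theta}$, we obtain
$$\theta'=a(\rho):=\frac{c(1-\rho^2)}{2\rho^2},\qquad\rho'^2=W(\rho^2),\qquad\rho''=\rho W'(\rho^2).\tag{3.1}$$
Since $W(0+)=-\infty$, we have $\inf\rho>0$. If $\rho=1$ somewhere, then $\rho'=0$ there, and $\rho\equiv1$ by uniqueness. Hence $\eta_q$ vanishes identically or has a strict sign.

Call $q$ *stable* if the one-dimensional version of $Q_q$ is nonnegative on $C_c^\infty(\mathbb R,\mathbb C)$.

**Lemma 8.**

1. *The modulus of a stable profile is constant or strictly monotone.*
2. *If a stable profile has $0<\eta_q\le2\delta$ at some point, then $c$ is a dark kink speed. If it has $-2\delta\le\eta_q<0$ at some point, then $c$ is a bright kink speed.*
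3. *If $W>0$ on $(1,\infty)$, then every profile has $\eta_q\ge0$.*

*Proof.* (1) For any nonvanishing function $\rho e^{i\theta}$, the Lagrangian $|q'|^2+V+c\langle iq,q'\rangle$ equals
$$\rho'^2+W(\rho^2)+\rho^2(\theta'-a(\rho))^2+c\theta'.$$
Expand to second order at the critical point $q$. For real compactly supported $\alpha,\beta$ we get
$$Q_q\big(e^{i\theta}(\alpha+i\rho\beta)\big)=\int\alpha'^2+Y\alpha^2+\rho^2\big(\beta'-a'(\rho)\alpha\big)^2,\qquad Y=\frac{d}{d\rho}\big(\rho W'(\rho^2)\big).$$
Take $\beta=\int_{-\infty}^xa'(\rho)\alpha$ up to the right end of the support of $\alpha$. Then let $\beta$ return linearly to zero over a length $L$. The last term contributes $O(1/L)$. So stability implies
$$\mathfrak q(\alpha):=\int\alpha'^2+Y\alpha^2\ge0$$
for all compactly supported $\alpha\in H^1$.

The bounded function $u=\rho'$ solves $u''=Yu$. Suppose $u(x_0)=0$, and put
$$\alpha_L=u\,\mathbf 1_{\{x>x_0\}}\,\chi\big((x-x_0)/L\big),$$
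where $\chi\in C_c^\infty$ equals $1$ near $0$. Integration by parts gives $\mathfrak q(\alpha_L)=O(1/L)$. For fixed $\varphi\in C_c^\infty$ and large $L$, it also gives $\mathfrak q(\alpha_L,\varphi)=-u'(x_0)\varphi(x_0)$. The Cauchy–Schwarz inequality for $\mathfrak q$ forces $u'(x_0)=0$, so $u\equiv0$.

(2) At the given point $\rho'^2=W>0$, so $\rho$ is strictly monotone. By (3.1), $W>0$ on the range of $\rho^2$, and $W=W'=0$ at both ends of this range. By the choice of $\delta$, one end is $1$. The other is the required $s_*$.

(3) Along a suitable sequence, $\rho\to\sup\rho$ and $\rho'\to0$. Thus $W(\sup\rho^2)=0$, and $\sup\rho\le1$. ∎

Now let $\psi_n$ be as in Theorem 3. Let $\mathcal Q$ be the set of all profiles for $(c,F)$ in case (a), and the set of stable ones in case (b). It is compact in $C^1_{\rm loc}$.

Call a sequence of subsets of $\mathbb R^2$ *small* if, for large $n$, they are covered by a number of unit discs independent of $n$. We regard profiles as functions on $\mathbb R^2$ independent of $y$.

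**Lemma 9.** *Fix $r,\varepsilon>0$. For large $n$ and every $z$ outside a small set, there is $q\in\mathcal Q$ with $\|\psi_n(z+\cdot)-q\|_{C^1(B_r)}<\varepsilon$.*

*Proof.* We claim that, for some $L$, the conclusion holds at $z$ whenever:

- $n\ge L$;
- $Z\le1/L$ on $B(z,L)$;
- in case (b), $Q_{\psi_n}\ge0$ on $C_c^\infty(B(z,L))$.

Otherwise, translates of counterexamples with $L\to\infty$ have a subsequence converging in $C^2_{\rm loc}$ to a solution with $Z=0$. This limit is a profile $q$. In case (b), its planar form is nonnegative. Testing with $\varphi(x)\chi(y/\ell)$ and letting $\ell\to\infty$ shows that $q$ is stable. So $q\in\mathcal Q$, a contradiction.

By Lemma 6(1), the second condition fails only on a small set. For the third, take a maximal disjoint family of discs of radius $L$ that each carry a negative test function. It has at most $\operatorname{ind}\psi_n$ members. Every point where the third condition fails lies within $2L$ of one of their centers. ∎

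## 4. Proof of Theorem 3

Suppose that $E=E(\psi_n)\to\infty$ along a subsequence. We use the notation of Section 2 for $(\psi_n,c_n,F_n)$, omit $n$, and pass to subsequences freely. The functions $sW(s)$ and $P(s)$ converge uniformly on $[0,M^2]$ to those of $(c,F)$.

### Step 1. The energy lies near $S$

By Lemmas 6(2) and 7,
$$\limsup_nE^{-1}\int_{\mathbb R^2\setminus U_r}e\le Cr^{-2}.$$
Since $e$ is bounded, $|U_{r_0}|\ge E/C$ for a fixed large $r_0$. Comparing discs centered on a maximal $2$-separated subset of $S$ gives $|U_{r_0}|\le(r_0+2)^2|U_1|$. Hence
$$|U_1|\ge E/C.\tag{4.1}$$
Since the kernel of $G$ is integrable, (2.7) gives
$$\|N\|_1\le CE,\qquad\lim_{r\to\infty}\limsup_nE^{-1}\int_{\mathbb R^2\setminus U_r}|N|=0.\tag{4.2}$$
For fixed $r$, the second formula in (2.7) gives
$$\int_{U_r}\big(Z+|N-P(s)|\big)\le C|U_r|^{1/2}\|Z\|_2=O(E^{9/10})=o(E).\tag{4.3}$$

### Step 2. The shape of $S$

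Let $\Omega$ be a component of $S$, and let $z$ be a point of $\overline\Omega$ with maximal $y$-coordinate. Then $|\eta(z)|=\delta$. Also $\eta_x(z)=0$, since otherwise the implicit function theorem would give higher points of $\Omega$. By (2.5), $Z(z)\ge\lambda_0$ for a fixed $\lambda_0>0$.

Cover $\{Z\ge\lambda_0\}$ by $K$ open unit discs, with $K$ independent of $n$. Assign each component of $S$ to a disc containing one of its highest boundary points. Let $S_k$ be the union of the $k$-th disc and the components assigned to it.

Each $S_k$ is connected, so its projections are intervals. By Lemma 7,
$$S\subset S_1\cup\dots\cup S_K,\qquad S_k\text{ has width }O(E^{1/2})\text{ and height }O(E).\tag{4.4}$$

### Step 3. $N$ has a sign

Write $t_-=\max(-t,0)$. We show that there are $\sigma\in\{\pm1\}$ and $\gamma>0$ with
$$\int_{\mathbb R^2}(\sigma N-\gamma\mathbf 1_{U_1})_-=o(E).\tag{4.5}$$
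By (4.2) and (4.3), it suffices to prove, for each fixed $r\ge1$, that
$$\int_{U_r}(\sigma P(s)-\gamma\mathbf 1_{U_1})_-=o(E).\tag{4.6}$$

**Case I: (a) holds, or (b) holds and $c$ is not a bright kink speed.**

By Lemmas 8 and 9, the set $\{\eta=-\delta\}\supset\partial S^-$ is small. The projections of a component of $S^-$ are intervals contained in the projections of its boundary. So the components have uniformly bounded diameter. Hence $S^-$ is small, and so is its $r$-neighborhood.

If $q\in\mathcal Q$ has $\eta_q>0$ somewhere, then $\eta_q>0$ everywhere, and
$$P(|q|^2)=2|q'|^2+\tfrac{c^2}2\eta_q>0.$$
By compactness, there is $\gamma>0$ such that $P(|q(0)|^2)\ge\gamma$ for all $q\in\mathcal Q$ with $\max_{[-1,1]}\eta_q\ge\delta/2$.

Outside a small set, each point of $U_r$ is within $r$ of $S^+$, and each point of $U_1$ is within $1$ of $S^+$. Given $\varepsilon>0$, Lemma 9 therefore yields
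$$P(s)\ge\gamma\mathbf 1_{U_1}-\varepsilon$$
on $U_r$ outside a small set. The integral in (4.6), with $\sigma=1$, is thus at most $\varepsilon C_rE+O(1)$. Since $\varepsilon$ is arbitrary, (4.6) follows.

**Case II: (b) holds and $c$ is not a dark kink speed.**

As in Case I, $S^+$ and its neighborhoods of fixed radius are small. We first show that
$$\int_{U_1}\eta_x^2=o(E).\tag{4.7}$$
For $q\in\mathcal Q$, the function $\eta_q$ is monotone, so $\int_{\mathbb R}\eta_q'^2\le C$. Moreover, if $\eta_q(x_0)\le-\delta/2$, the same holds on a half-line starting at $x_0$.

Fix $L\ge8$. By Lemma 9, every $z\in U_1$ outside a small set satisfies
$$\int_{B(z,L)}\eta_x^2\le CL,\qquad\int_{B(z,L/2)}\eta^2\ge L^2/C,$$
with $C$ independent of $L$. By the second inequality, a maximal $L$-separated family of such points has at most $CE/L^2$ members. The first then gives $\int_{U_1}\eta_x^2\le CE/L+O_L(1)$. This proves (4.7).

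From (2.5), (4.3) and (4.7) we obtain
$$\int_{U_1}|sW(s)|=o(E).\tag{4.8}$$
On a disc of fixed radius around any point of $\partial S$, we have $sW(s)\ge1/C$. Thus $\int_{B(z,r+1)\cap U_1}|sW|\ge1/C$ for every $z\in U_r\setminus S$. Integrating in $z$ gives $|U_r\setminus S|=o(E)$, and hence $|U_r\setminus S^-|=o(E)$.

On $S^-$ we have $s>1+\delta$. So, for a fixed $\gamma>0$,
$$-P(s)=\frac{c^2(s-1)}{2s}-2W(s)\ge\gamma-2|sW(s)|.$$
Together with (4.8), this proves (4.6) with $\sigma=-1$.

Since $c\notin\Sigma$ in case (b), the two cases are exhaustive.

### Step 4. Rescaling

By (4.1), we may assume that at least $E/C$ of the area of $U_1$ lies within distance $1$ of $S_1$. Translate so that $0\in S_1$.

By (4.4), each set $E^{-1}S_k$ either escapes to infinity or converges in Hausdorff distance to a compact vertical segment, possibly a point. Let $\Gamma$ be the union of these finitely many limits.

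Define measures of uniformly bounded variation by
$$\int\varphi\,d\mu_n=\frac\sigma E\int N(z)\varphi(z/E)\,dz,\qquad\int\varphi\,d\omega_n=\frac1E\int_{U_1}\varphi(z/E)\,dz.$$
Let $\mu$ and $\omega$ be their vague limits. They have the following properties.

- By (4.5), $\mu\ge\gamma\omega\ge0$.
- By (4.2), $\mu$ is supported in $\Gamma$.
- By the choice of $S_1$, $\omega\ne0$.
- The measure $\omega$ dominates length measure on $\Gamma$. Indeed, at each height in the $y$-projection of $S_k$, apart from a set of length at most $2$, the set $U_1$ contains a horizontal segment of length $2$ centered in $S_k$.

Applying Lemma 6(3) to $E\,\Phi(z/E)$ and passing to the limit gives
$$\Big|\int\Phi_{xy}\,d\mu\Big|\le C\|\nabla^2\Phi\|_2\qquad(\Phi\in C_c^\infty).\tag{4.9}$$

The measure $\mu$ has no atoms. To see this, take $\Phi$ with $\Phi_{xy}(0)=1$ and test (4.9) with $\varepsilon^2\Phi((z-z_0)/\varepsilon)$. As $\varepsilon\to0$, the left side tends to $\mu(\{z_0\})$, while the right side is $O(\varepsilon)$.

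Since $\mu\ne0$, some component of $\Gamma$ is therefore a segment of positive length. Move its upper endpoint to the origin. Then $\Gamma\cap B_d=\{0\}\times(-d,0]$ for some $d>0$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $L\ge1$ put
$$\Phi(z)=x\,\chi\big(L^{-1}\log(d/|z|)\big).$$
This function is smooth, is supported in $B_d$, and equals $x$ near the origin. On $\Gamma\cap B_d$ we have $\Phi_{xy}\ge0$, and $\int_{-d}^0\Phi_{xy}(0,y)\,dy=1$. Hence
$$\int\Phi_{xy}\,d\mu\ge\gamma.$$
On the other hand, $\nabla^2\Phi$ is supported in $\{de^{-2L}\le|z|\le de^{-L}\}$ and is bounded by $C/(L|z|)$. So $\|\nabla^2\Phi\|_2^2\le C/L$. For large $L$ this contradicts (4.9). ∎

## 5. Approximate waves

We construct waves for nearby parameters using Struwe's monotonicity argument [15] together with an index bound, as in [1]. We work on tori, as in [12].

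**Proposition 10.** *Let $c\in(0,c_s)$. Suppose that $F=-c^2$ for large $s$, and that $F<-c^2/4$ on $[s_1,\infty)$ for some $s_1>1$. For each $\varepsilon\in(0,1]$ there are $\tau\in[0,\varepsilon]$ and a nonconstant wave $\psi$ for*
$$c_\tau=c/\sqrt{1+\tau},\qquad F_\tau(s)=F(s)+2\tau(1-s),$$
*with $|\psi|^2\le s_1$, $\operatorname{ind}\psi\le1$ and $A(\psi)\le A_0$. The constant $A_0$ depends only on $c$ and $F|_{[0,1]}$.*

*Proof.* For large $\ell$, let $\mathbb T=(\mathbb R/\ell^2\mathbb Z)\times(\mathbb R/\ell\mathbb Z)$. For $t\in[0,1]$ set
$$I_t(\psi)=\int_{\mathbb T}\big(|\nabla\psi|^2+V+cj_1\big)+tH(\psi),\qquad H(\psi)=\int_{\mathbb T}|\psi_y|^2+\varepsilon\big(|\psi_x|^2+\eta^2\big).$$
These functionals are $C^2$ on $H^1(\mathbb T)$. They are coercive, because $V\ge c^2s-C$ and $cj_1\ge-\frac12|\psi_x|^2-\frac12c^2s$.

**Mountain-pass geometry.** For real $u,v$,
$$I_0(1+u+iv)=\int\big(|\nabla u|^2+|\nabla v|^2+c_s^2u^2+2cuv_x\big)+o(\|u+iv\|_{H^1}^2).$$
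Since $c<c_s$, the quadratic part is coercive on $\{\int v=0\}$. Let $\mathcal S$ be the circle of constants of modulus one. By phase invariance there are $d,\beta>0$, depending on $\ell$, such that $I_t\ge0$ within $H^1$-distance $d$ of $\mathcal S$, and $I_t\ge\beta$ at distance exactly $d$.

Choose a smooth $\theta(x)$ that passes from $0$ to $-2\pi$ on a compact interval, so slowly that $\int(2\theta'^2+c\theta')<0$. Put $\phi=\zeta(y)(e^{i\theta}-1)$. Here $0\le\zeta\le1$ is a cutoff equal to $1$ on a long interval, with transitions of fixed shape. If that interval is long enough, then
$$I_t(1+\phi)\le-1,\qquad\max_{0\le\lambda\le1}I_t(1+\lambda\phi)\le C_0$$
for all $t$, all $\varepsilon$ and all large $\ell$. Since $|1+\lambda\phi|\le1$, the constant $C_0$ depends only on $c$ and $F|_{[0,1]}$.

**A critical point with $H$ bounded.** Let $X_k$ be the space of trigonometric polynomials of degree at most $k$, and let $\phi_k$ be the projection of $\phi$ onto it. Apply Sard's theorem to the $C^1$ maps $\nabla(I_t|_{X_k})$, and then Fubini's theorem. This gives $g\in X_k$, with $\|g\|_2\le1/k$, such that
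$$I_{t,g}=I_t-\langle g,\cdot\rangle_{L^2}$$
is a Morse function on $X_k$ for almost every $t$.

Let $b(t)$ be its mountain-pass level over paths in $X_k$ from $1$ to $1+\phi_k$. For large $k$, the endpoint values are below $\beta/2$, and $\beta/2\le b(t)\le C_0+1$.

When $I_{t,g}$ is Morse, the level $b(t)$ contains a critical point of index at most one. Otherwise, crossing this level would attach only cells of dimension at least two, which cannot join two path components of a sublevel set (see [4]).

The function $b$ is nondecreasing. So we can choose a Morse parameter $t\in(0,1)$ at which $b'(t)$ exists and is at most $C_0+1$. Take Morse parameters $t_i\downarrow t$, and critical points $u_i$ of index at most one at the levels $b(t_i)$.

A subsequence converges to a critical point $u$ at level $b(t)$, of index at most one. Since $u$ is nondegenerate, the $u_i$ eventually lie on the $C^1$ curve of critical points through $u$. Differentiating the critical value along this curve gives
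$$H(u)=b'(t)\le C_0+1.$$

Now let $k\to\infty$. These critical points are bounded in $H^1$ by coercivity, and then in $H^2$ by their Galerkin equations. A subsequence converges in $H^1$ to a critical point $\psi$ of $I_t$, for some $t\in[0,1]$. It satisfies
$$0<I_t(\psi)\le C_0+1,\qquad H(\psi)\le C_0+1.$$
Its index is at most one, because $\bigcup_kX_k$ is dense.

Put $\tau=\varepsilon t$ and replace $\psi$ by $\psi(\sqrt{1+\tau}\,x,\sqrt{1+t}\,y)$. We obtain a solution of (1.1) for $(c_\tau,F_\tau)$, with periods comparable to $\ell^2$ and $\ell$. By (2.6), $|\psi|^2<s_1$. On a period cell,
$$\int|\psi_y|^2\le A_0:=2(C_0+1),\qquad\int e+\Big|\int j_1\Big|\le C/\varepsilon,\tag{5.1}$$
with $C$ independent of $\ell$. The bound on $\int j_1$ follows from the bounds on $I_t$ and $H$.

**Nonvanishing.** Fix $\varepsilon$, and suppose that $\|\eta\|_\infty\to0$ as $\ell\to\infty$. Write $\psi=\rho e^{i\theta}$, where $\theta$ increases by $2\pi n_1$ and $2\pi n_2$ over the two periods.

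The Cauchy–Schwarz inequality on vertical circles gives $n_2^2\ell\le CA_0$. Since $\theta_x=j_1+\eta\theta_x$, (5.1) gives $|n_1|\ell\le C/\varepsilon$. Hence $\theta$ is periodic for large $\ell$.

The polar equations are
$$-\Delta\rho+\rho\big(|\nabla\theta|^2+c_\tau\theta_x-F_\tau(\rho^2)\big)=0,\qquad\operatorname{div}(\rho^2\nabla\theta)=\tfrac{c_\tau}2\eta_x.$$
Test them with $u=\rho-1$ and $-\theta$, respectively, and add:
$$\int|\nabla u|^2+|\nabla\theta|^2+(c_s^2+4\tau)u^2+2c_\tau u\theta_x=o(1)\int\big(u^2+|\nabla\theta|^2\big).$$
Since $c_\tau\le c<c_s$, this forces $\psi\in\mathcal S$ for large $\ell$. That contradicts the positivity of the critical value.

Thus, after translations, $|\eta(0)|$ stays bounded away from zero along a sequence $\ell\to\infty$. Along a subsequence, $\tau$ converges and $\psi$ converges in $C^2_{\rm loc}$. By (5.1) and Fatou's lemma, the limit is a wave with $A\le A_0$. It is nonconstant, because $\eta(0)\ne0$ and $\eta\in L^2$. Its index is at most one, because a two-dimensional negative subspace of $C_c^\infty$ would persist for large $\ell$. ∎

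## 6. Proofs of Theorem 1 and the corollaries

**Proof of Theorem 1.** We first show that, for all small $\varepsilon$, Proposition 10 yields uniformly bounded waves for $(c_\tau,F_\tau)$ with the original $F$.

*Under (F2)(i).* Modify $F$ on $(s_1,\infty)$ so that it stays below $-c^2/4$ and eventually equals $-c^2$. The resulting waves satisfy $|\psi|^2\le s_1$, so the modification does not affect them.

*Under (F2)(ii).* Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For large $L$, apply Proposition 10 to
$$\tilde F=\chi(s/L)F-(1-\chi(s/L))c^2,$$
with $s_1=2L$ and $\varepsilon\le L^{-2}$. We claim that $M=\|\psi\|_\infty$ is bounded by a constant $M_0$ independent of $L$ and $\varepsilon$. All constants in the proof of this claim are independent of $L$, $\varepsilon$ and $M$.

Suppose $M$ is large. Put $\kappa=M^p$ and $u(z)=\psi(z/\kappa)/M$. Then $|u|\le1$, and $u$ solves (1.1) with speed $c_\tau/\kappa$ and nonlinear term $\kappa^{-2}\tilde F_\tau(M^2|u|^2)u$. By (F2)(ii), this term and its differential are bounded on $\{|u|\le1\}$. As in (2.1),
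$$|\nabla u|\le C,\qquad\|u_y\|_{H^1}\le C\|u_y\|_2\le C/M.$$
Define
$$w(z)=\frac{(D+c_\tau J)(z/\kappa)}{M^2\kappa^2},\qquad g(z)=\frac{(T+c_\tau j_2)(z/\kappa)}{M^2\kappa^2}.$$
Then $w_x+g_y=0$ by (2.2), and $|w_y|+|g|\le C(|u_y|+|\nabla u_y|)$. Lemma 5 and Chebyshev's inequality give
$$|\{w+|u_y|^2\ge\lambda\}|\le C(\lambda)M^{-2}.\tag{6.1}$$

On the other hand, $|\psi_x|^2+c_\tau j_1\ge-c_\tau^2s/4$. Since $\tau\le L^{-2}$, it follows that wherever $1\le s\le L$,
$$D+c_\tau J+|\psi_y|^2\ge\int_1^s\Big(\tilde F_\tau+\frac{c_\tau^2}4\Big)-\frac{c_\tau^2}4\ge\frac{s^{p+1}}C-C.$$
The function $|u|$ has supremum $1$ and tends to $1/M$ at infinity, so it takes the value $1/2$. Hence $1/4\le|u|\le2/3$ on a disc of fixed radius. There $M^2/16\le s\le L$, so $w+|u_y|^2\ge1/C$. For large $M$ this contradicts (6.1), which proves the claim. Fix $L>M_0^2$. Then the truncation does not affect the waves.

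*Passage to the limit.* In both cases, let $\varepsilon\to0$. Theorem 3(b) bounds the energies of the resulting waves. By Lemma 6(4), we may translate them so that $e(0)\ge1/C$.

A subsequence converges in $C^2_{\rm loc}$ to a wave for $(c,F)$ with $e(0)>0$. A constant wave has $e\equiv0$, so this wave is nonconstant. The index bound passes to the limit as before. ∎

**Proof of Corollary 2.** Under $(\star)$,
$$W'(s)=-F(s)-\tfrac{c^2}4(1-s^{-2})\ge\tfrac14(c_s^2-c^2)(1-s^{-2})>0\qquad(s>1).$$
So $W>0$ on $(1,\infty)$, and $\Sigma$ is empty. Also $\limsup_{s\to\infty}F\le-c_s^2/4<-c^2/4$, so (F2)(i) holds.

Now let $F$ be a polynomial. It satisfies (F2)(i) if its leading coefficient is negative, and (F2)(ii) otherwise. The function $h=4sV/(1-s)^2$ is a polynomial of the same degree as $F$, and
$$W=\frac{(1-s)^2}{4s}(h-c^2).$$
If $c\in\Sigma$, then $h-c^2$ has a multiple root in $(0,1)$ and another in $(1,\infty)$. In particular $c^2$ is a critical value of $h$, so $\Sigma$ is finite.

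Since $h(0)=0<c^2<c_s^2=h(1)$, the number of roots in $(0,1)$, counted with multiplicity, is odd. It is therefore at least three, and $\deg F\ge5$. Thus $\Sigma$ is empty when $\deg F\le4$. Theorem 1 now gives all the assertions. ∎

**Proof of Corollary 4.** By $(\star)$ and (2.6), waves with speeds in a compact subset of $(0,c_s)$ are uniformly bounded. Since $W>0$ on $(1,\infty)$, Theorem 3(a) with $\tau_n=0$ gives the energy bound.

Fix $c$. Nonconstant waves exist by Corollary 2. Take a sequence of them minimizing $A$. Its energies are bounded, and by Lemma 6(4) we may translate so that $e(0)\ge1/C$. A subsequence converges locally to a nonconstant wave. By Fatou's lemma, this wave minimizes $A$. ∎

Numerical computations of planar waves for a range of general nonlinearities can be found in [7].
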